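# Polynomial-Time Moment Inversion for Gaussian Mixtures with Unequal Variances

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to compute a Gaussian mixture $\sum_{i=1}^k w_i\,\mathcal N(\mu_i,\Sigma_i)$ from its moments when the weights, means and covariances are all unknown. On the line, $4k-2$ moments determine the mixture, but the known general methods for computing it take time exponential in $k$. There are two obstacles: (1) unequal variances destroy the Hankel structure behind Prony's method; (2) components may collide or have vanishing weights. We handle the first with a differential operator that annihilates every component of the moment generating function. We handle the second with a *splitting inequality* that is uniform over collisions. As a result, every univariate mixture is recovered from $(5k^2+3k-4)/2$ exact moments by linear algebra and univariate root finding. In dimension $d$, every mixture with bounded parameters is recovered to Wasserstein error $\varepsilon$ from $O(k^2d^2)$ approximate moments, in time polynomial in $k$, $d$ and $\log(1/\varepsilon)$. No separation or genericity is assumed.

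## 1 Introduction

The method of moments began with Pearson [18], who fitted two Gaussians with unequal variances by reducing the moment equations to a polynomial of degree nine. When all components share one variance, the equations can be solved efficiently for any number of components by Prony's method, that is, by Gauss quadrature [16, 24, 5]. No comparable procedure has been available for Pearson's own model. We consider that model with any number of components and in any dimension:
$$
P_G=\sum_{i=1}^k w_i\,\mathcal N(\mu_i,\Sigma_i),\qquad G=\sum_{i=1}^k w_i\,\delta_{(\mu_i,\Sigma_i)}. \tag{1}
$$

**Problem setup.** Let $\mathcal G_k$ be the set of probability measures $G$ with at most $k$ atoms, each satisfying $\|\mu_i\|_2\le1$ and $0\preceq\Sigma_i\preceq I_d$. Any known bound on the parameters reduces to this one by rescaling. The distance between two atoms is $\max\{\|\mu-\mu'\|_2,\|\Sigma-\Sigma'\|_{\rm op}\}$, and $W_1$ is the corresponding Wasserstein distance. We ask:

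> Given polynomially many moments of $P_G$, each to polynomially many digits, can $G$ be computed to accuracy $\varepsilon$ in time polynomial in $k$, $d$ and $\log(1/\varepsilon)$?

To our knowledge this was open even for $d=1$, exact moments and generic parameters.

**Contribution.** We answer the question affirmatively. Prony's method rests on a differential equation with constant coefficients, and unequal variances admit no such equation. We allow polynomial coefficients instead. The main difficulty is then stability. Nearby components can cancel to high order, in part through the heat equation [10], so the individual components cannot be controlled. Our results are as follows.

**1. Exact moments.** The first $(5k^2+3k-4)/2$ moments of a univariate mixture yield all its parameters. The cost is $O(k^6)$ arithmetic operations and root extraction for at most $2k$ polynomials of degree less than $2k$ (Theorem 4.1).

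**2. Approximate moments.** One algorithm, polynomial in the bit model, uses $O(k^2d^2)$ moments of order $O(k^2)$, each known to within $\eta$ (Theorem 4.3). It is deterministic for $d=1$ and uses one random direction otherwise. Below, $C$ is an absolute constant.

**2.1. Arbitrary mixtures.** If $\eta\le(\varepsilon/2kd)^{Ck^3}$, it returns $\widehat G$ with at most $k$ atoms and $W_1(\widehat G,G)\le\varepsilon$.

**2.2. Separated mixtures.** Suppose that the weights and the distances between atoms are at least $\delta$. If $\eta\le\varepsilon(\delta/2kd)^{Ck^2}$, it recovers every parameter to within $\varepsilon$. With empirical moments this gives the rate $n^{-1/2}$.

**Comparing to earlier moment methods.** The algorithms of [11, 17, 3] search a grid in the parameter space, and Moitra and Valiant [17] show that $4k-2$ moments suffice on the line. Such a search takes time exponential in both $k$ and $\log(1/\varepsilon)$. Hardt and Price [9] give a stable version of Pearson's solution for $k=2$. For $k=3$, the analogue of Pearson's polynomial already has degree 225 [1]. The homotopy method of [15] tracks a number of paths that grows at least exponentially in $k$. Wu and Yang [24] treat a common variance efficiently and list location-scale mixtures among the extensions and open problems. The polynomial-time methods of [8, 7] need high dimension and non-degenerate parameters.

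**Other related work.** The idea of finding a differential equation for a sum, and showing by a Wronskian that it annihilates each summand, comes from work on sums of powers of polynomials [13, 6, 22, 12]. Theorem 4.1 adapts that scheme, in particular the one of García-Marco, Koiran and Pecatte [6], to a truncated moment generating function. Wronskian bounds on zeros go back at least to [23]. Differential relations among moments are used by Batenkov [2] for piecewise D-finite densities, and by di Dio [4], who obtains simple formulas for mixtures with equal variances. Our search for near-solutions resembles the MUSIC method [21], and the random projection follows [11, 17]. The main new tools are the uniform stability bounds in Theorems 3.1 and 3.2.

**Organization.** Section 2 introduces the annihilating operators. Section 3 states the two stability bounds, Section 4 gives the algorithms and their guarantees, and Section 5 concludes. All proofs are in the appendices.

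**Notations.** For $\theta=(\mu,v)\in\mathbb R^2$, put $|\theta|=\max\{|\mu|,|v|\}$ and
$$
e_\theta(z)=\exp(\mu z+vz^2/2).
$$
Let $\Theta=[-1,1]\times[0,1]$. For a series $f=\sum_j a_jz^j$, put $\|f\|=\sum_j|a_j|$ and $\|f\|_N=\sum_{j\le N}|a_j|$. Both are submultiplicative, and $\|e_\theta^{\pm1}\|\le5$ on $\Theta$. The Euclidean norm of a vector, or of the coefficients of a polynomial, is $|\cdot|_2$. The Wronskian is $W(h_1,\dots,h_n)=\det(h_i^{(j-1)})$, and the empty Wronskian is 1. We write $a/bc$ for $a/(bc)$. Constants in $O(\cdot)$ are absolute, and $D=2k-1$ throughout.

## 2 Preliminaries

### 2.1 Identifiability from Taylor Coefficients

A univariate mixture with atoms $\theta_i=(\mu_i,v_i)$ and moments $m_j$ has moment generating function
$$
F(z)=\sum_{j\ge0}\frac{m_j}{j!}z^j=\sum_i w_i\,e_{\theta_i}(z).
$$
Differentiation produces polynomial factors, so we need linear independence with such factors allowed.

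**Lemma 2.1.** *Let $\theta_1,\dots,\theta_n\in\mathbb R^2$ be distinct, and let $p_1,\dots,p_n$ be nonzero complex polynomials of degree at most $\ell$. Put $B=n\ell+\binom n2$. Then*
$$
W(p_1e_{\theta_1},\dots,p_ne_{\theta_n})=P\prod_i e_{\theta_i}
$$
*for a nonzero polynomial $P$ of degree at most $B$. Moreover, $\sum_ip_ie_{\theta_i}$ vanishes at $0$ to order at most $B+n-1$.*

We call $P$ the *polynomial part* of the Wronskian.

### 2.2 Annihilating Operators

**Definition 2.2.** Let $\mathcal D$ be the space of operators $L=\sum_{a+b\le D}c_{ab}\,z^a\partial^b$ with real coefficients. We call $L$ *normalized* if $\max|c_{ab}|=1$. For a polynomial $g$, put
$$
T_\theta g=L(ge_\theta)/e_\theta .
$$
This is a polynomial in $z$ of degree at most $D+\deg g$, whose coefficients are polynomials in $\theta$.

**Proposition 2.3.** *Let $F=\sum_iw_ie_{\theta_i}$ have at most $k$ distinct atoms and nonzero weights. Put $N_0=2k^2+\binom k2-1$.*

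*(a) Some nonzero $L\in\mathcal D$ annihilates every $e_{\theta_i}$.*

*(b) Every $L\in\mathcal D$ with $\|LF\|_{N_0}=0$ annihilates every $e_{\theta_i}$.*

The condition in (b) is the linear system
$$
\sum_{a+b\le D,\ a\le j}c_{ab}\,\frac{m_{j-a+b}}{(j-a)!}=0,\qquad 0\le j\le N_0. \tag{2}
$$
It replaces the Hankel system of Prony's method.

**Example 2.4.** For two centered components with variances $v_1$ and $v_2$, one can take
$$
L=z\partial^2-\partial-(v_1+v_2)z^2\partial+v_1v_2z^3 .
$$
Then $T_{(0,v)}1=z^3(v-v_1)(v-v_2)$, so the variances are the roots of the leading coefficient.

## 3 From the Accuracy of Moments to the Accuracy of Components

With approximate moments, $LF$ is only small. We must show that $L$ still nearly annihilates each cluster of components, and that it cannot do so at many different places.

### 3.1 Splitting a Sum into Two Groups

**Theorem 3.1 (Splitting inequality).** *There is an absolute constant $C_1$ with the following property. Let $n\ge1$, $N\ge n(n+\ell)$ and $0<r\le1$. Let $f_1$ and $f_2$ be sums of terms $p\,e_\theta$ with $\theta\in\Theta$ and $\deg p\le\ell$, with at most $n$ terms in total. Assume that every $\theta$ in $f_1$ is at distance at least $r$ from every $\theta$ in $f_2$. Then*
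$$
\|f_1\|_N\le(2N/r)^{C_1N}\,\|f_1+f_2\|_N .
$$

The proof is in Appendix B.2. Two features matter.

**(i)** Nothing is assumed inside either group. Its parameters may collide, and its coefficients may be arbitrarily large and cancel.

**(ii)** The power of $r$ has the right order when $\ell\ge n\ge2$ and $N=n(n+\ell)$. Take a nonzero $g=\sum_{i=1}^np_i(z)\exp(iz)$, with $i$ the summation index, that vanishes at 0 to the maximal order $n(\ell+1)-1$. Splitting one term off $g(rz)$ and letting $r\to0$ shows that the power is at least $(n-1)(\ell+1)$.

### 3.2 Counting Approximate Solutions

For $L\in\mathcal D$ and $\tau>0$, define
$$
S(L,\tau)=\big\{\theta\in\Theta:\ |T_\theta g|_2\le\tau|g|_2\text{ for some real polynomial }g\ne0\text{ of degree at most }D\big\}.
$$

**Theorem 3.2.** *There is an absolute positive integer $C_2$ with the following property. If $L\in\mathcal D$ is normalized, $0<r\le1$ and $\tau\le(r/2k)^{C_2k}$, then $S(L,\tau)$ is covered by $D$ open balls of radius $r$.*

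The proof is in Appendix B.3. This is a stable form of the fact that an equation of order $D$ has at most $D$ independent solutions.

## 4 Algorithms and Convergence Rates

### 4.1 Exact Moments

**Algorithm 1.**

1. Find a nonzero solution $L$ of (2). Let $D'$ be the largest value of $a+b$ with $c_{ab}\ne0$.
2. Find the real roots of $\sigma(v)=\sum_{a+b=D'}c_{ab}v^b$.
3. For each root $v$, find the real $\mu$ at which all coefficients of $T_{(\mu,v)}1$ vanish. Let $\mathcal C$ be the resulting set of pairs.
4. Solve the linear system $\|F-\sum_{\theta\in\mathcal C}x_\theta e_\theta\|_{N_0}=0$. Return the pairs with $x_\theta\ne0$, with weights $x_\theta$.

**Theorem 4.1.** *Given the moments of order at most $(5k^2+3k-4)/2$ of any mixture of at most $k$ univariate Gaussians, Algorithm 1 returns its weights, means and variances. It uses $O(k^6)$ arithmetic operations and extracts the roots of at most $2k$ univariate polynomials of degree at most $2k-1$.*

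The proof is in Appendix A.3. No bound on the parameters is needed.

### 4.2 Approximate Moments

Fix $u\in\mathbb R^d$ with $\|u\|_2\le1$, and put $\theta_i=(u^\top\mu_i,\,u^\top\Sigma_iu)\in\Theta$. For $0<\gamma\le1$, we call $u$ *$\gamma$-faithful* for $G$ if $|\theta_i-\theta_j|$ is at least $\gamma$ times the distance between atoms $i$ and $j$, for all $i,j$. When $d=1$, the choice $u=1$ is 1-faithful.

**Proposition 4.2.** *Let $q=300k^2$, and let $x$ be uniform on $\{1/q,2/q,\dots,1\}^d$. For each $G\in\mathcal G_k$, the vector $u=x/d$ is $(9d^3q^3)^{-1}$-faithful with probability at least $0.99$.*

The proof is in Appendix D. Now set
$$
\ell=2C_2k+2,\qquad N=19k(19k+\ell),\qquad M=N+D=O(k^2).
$$
The input consists of rational numbers $\widehat m_{\psi,j}$ with
$$
\big|\widehat m_{\psi,j}-\mathbb E[\psi(X)(u^\top X)^j]\big|\le\eta,\qquad 0\le j\le M, \tag{3}
$$
where $X\sim P_G$ and $\psi$ ranges over the monomials $1$, $x_a$, $x_ax_b$. For $d=1$ these are the ordinary moments of order at most $M+2$. Put $\widehat F_\psi=\sum_{j\le M}\widehat m_{\psi,j}z^j/j!$, and write $\widehat F$ when $\psi=1$.

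The algorithm has two rational parameters $0<s\le1/20$ and $0<\xi_0\le1$. Let $C_3\ge2C_2$ be the absolute integer in Lemma C.1. Define
$$
\tau=(r/2k)^{C_2k},\qquad \xi=(2k/s)^{C_3k^2}\tau, \tag{4}
$$
where $r$ is the largest integer power of two for which $\xi\le\xi_0$.

**Algorithm 2.**

1. Find a normalized $L\in\mathcal D$ minimizing $\|L\widehat F\|_N$.
2. Let $\mathcal C$ be the set of centers of the closed dyadic squares of side $r$ in $\Theta$ that meet $S(L,\tau)$. Join two centers if their distance is less than $s$, and call the connected components *groups*.
3. For each $\psi$, find polynomials $p_c^\psi$ of degree at most $\ell$ minimizing $\|\widehat F_\psi-\sum_{c\in\mathcal C}p_c^\psi e_c\|_N$. For each group $\Gamma$, put $\widehat y_\Gamma(\psi)=\sum_{c\in\Gamma}p_c^\psi(0)$.
4. Keep the groups with $\widehat w_\Gamma:=\widehat y_\Gamma(1)>\sqrt\xi$. Return the measure $\widehat G$ with weights proportional to $\widehat w_\Gamma$ and atoms
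$$
\widehat\mu_\Gamma=\frac{\widehat y_\Gamma(x)}{\widehat w_\Gamma},\qquad
\widehat\Sigma_\Gamma=\frac{\widehat y_\Gamma(xx^\top)}{\widehat w_\Gamma}-\widehat\mu_\Gamma\widehat\mu_\Gamma^\top+\frac{11d\,\xi}{\widehat w_\Gamma}I_d .
$$

**Theorem 4.3.** *There is an absolute constant $C$ such that the following holds. Let $\varepsilon,\gamma,\delta\in(0,1]$ be rational, let $G\in\mathcal G_k$, let $u$ be $\gamma$-faithful for $G$, and assume (3).*

*(a) (Arbitrary mixtures) Take $s=\gamma\varepsilon/80k$ and $\xi_0=(\varepsilon/100kd)^2$. If*
$$
\eta\le(\gamma\varepsilon/2kd)^{Ck^3},
$$
*then $\widehat G$ has at most $k$ atoms and $W_1(\widehat G,G)\le\varepsilon$.*

*(b) (Separated mixtures) Suppose that all weights and all distances between atoms are at least $\delta$. Take $s=\gamma\delta/20k$ and $\xi_0=\varepsilon\delta^2/100kd$. If*
$$
\eta\le\varepsilon\,(\gamma\delta/2kd)^{Ck^2},
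$$
*then $\widehat G$ and $G$ have the same number of atoms. After relabeling, corresponding atoms and weights differ by at most $\varepsilon$.*

*In both cases the output covariances are positive semidefinite. The number of bit operations is polynomial in $k$, $d$ and the bit lengths of $\varepsilon,\gamma,\delta$ and the input moments.*

The proof is in Appendix C. It has two immediate consequences.

**(i)** By part (a) and Proposition 4.2, $O(k^3\log(2kd/\varepsilon))$ bits of each moment suffice. This answers the question in Section 1.

**(ii)** If the parameters are rational numbers of at most $b$ bits, then part (b) with $\delta=\varepsilon=2^{-2b-2}$, followed by continued fraction rounding, recovers them exactly in polynomial time.

### 4.3 Empirical Moments

**Corollary 4.4.** *Choose $u$ as in Proposition 4.2, and run Algorithm 2 on the rounded empirical moments of $n$ independent observations from $P_G$. With probability at least $0.98$, conclusion (a) holds when $n\ge(2kd/\varepsilon)^{C'k^3}$. Under the separation assumption, conclusion (b) holds with the same probability when $n\ge(2kd/\delta)^{C'k^2}\varepsilon^{-2}$. Here $C'$ is an absolute constant.*

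The proof is in Appendix D. A sample size exponential in $k$ is unavoidable for parameter estimation [17]. The exponents in the corollary are not optimal, and we claim no improvement in univariate sample complexity. The gain lies in the step from moments to parameters.

## 5 Conclusion

The moment equations of a Gaussian mixture can be inverted in polynomial time for any number of components, in any dimension, and with unequal covariances. The inversion needs only polynomially many digits, even when components collide or weights vanish. Our method uses $O(k^2)$ univariate moments, whereas $4k-2$ determine the mixture. We leave open whether $O(k)$ moments can be inverted in polynomial time, and whether the minimax rate can be attained with post-processing time polynomial in $k$ and $\log n$. We have not studied the algorithms numerically.

## A Proofs for Exact Moments

### A.1 Proof of Lemma 2.1

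In a nontrivial linear combination of the $p_ie_{\theta_i}$, the term with lexicographically largest $(v_i,\mu_i)$ dominates as $z\to+\infty$. The functions are therefore linearly independent. Since they are analytic, their Wronskian is not identically zero.

The $j$th derivative of $p_ie_{\theta_i}$ is $e_{\theta_i}$ times a polynomial of degree at most $\ell+j$. This gives $\deg P\le B$. Replacing the first function by $f=\sum_ip_ie_{\theta_i}$ leaves the Wronskian unchanged. Hence $\operatorname{ord}_0f-(n-1)\le\operatorname{ord}_0P\le B$. ∎

### A.2 Proof of Proposition 2.3

Each condition $T_{\theta_i}1=0$ consists of $D+1=2k$ linear equations in $L$. Since $\dim\mathcal D=k(2k+1)>2k^2$, part (a) follows.

For (b), write $LF=\sum_iw_i(T_{\theta_i}1)e_{\theta_i}$. If some term is nonzero, Lemma 2.1 bounds the order of vanishing by $kD+\binom k2+k-1=N_0$. This contradicts $\|LF\|_{N_0}=0$. ∎

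### A.3 Proof of Theorem 4.1

System (2) uses moments of order at most $N_0+D=(5k^2+3k-4)/2$. By Proposition 2.3 it has a nonzero solution, and every solution satisfies $T_{\theta_i}1=0$ for all $i$.

The coefficient of $z^{D'}$ in $T_{(\mu,v)}1$ is $\sigma(v)$, a nonzero polynomial of degree at most $D$. Thus $\mathcal C$ is exactly the set of $\theta\in\mathbb R^2$ with $Le_\theta=0$, and it contains every atom. The corresponding functions are independent solutions of an equation of order at most $D$, so $|\mathcal C|\le D$. In particular, for each $v$ the polynomials in $\mu$ in Step 3 are not all zero. It suffices to find the roots of their greatest common divisor, which has degree at most $D$.

The true weights solve Step 4. The solution is unique by Lemma 2.1 with $\ell=0$, because $\binom D2+D-1=2k^2-k-1\le N_0$. Gaussian elimination in Step 1 costs $O(k^6)$ and dominates the remaining arithmetic. ∎

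## B Proofs for the Stability Bounds

### B.1 Wronskians on a Zero-Free Annulus

Let $P\ne0$ be a polynomial all of whose zeros are at distance at least $\rho$ from $z$. Factoring $P$ gives
$$
\left|\frac{P'(z)}{P(z)}\right|\le\frac{\deg P}{\rho},\qquad
|P(z)|\ge\|P\|\left(\frac{\rho}{1+|z|+\rho}\right)^{\deg P}. \tag{5}
$$
For the second bound, use submultiplicativity and the inequality $1+|\alpha|\le|z-\alpha|(1+|z|+\rho)/\rho$ for each zero $\alpha$.

**Lemma B.1.** *Let $\mathcal P$ be a collection of at most $4N^2$ nonzero polynomials of degree at most $N$. Let $0<r\le1$ and $\Lambda=21N^3$. There is $R\in[2,4N\Lambda^2/r]$ such that on the annulus $\mathcal A=\{z:||z|-R|\le1\}$, every $P\in\mathcal P$ satisfies*
$$
|P'/P|\le r/4\Lambda,\qquad |P|\ge\Lambda^{-\deg P}\|P\|.
$$

*Proof.* Put $\rho=4N\Lambda/r$. Consider the radii $R=(4j+2)\rho$ for $0\le j\le4N^3$. The open annuli $||z|-R|<2\rho$ are disjoint, and there are at most $4N^3$ zeros. So one of these annuli contains no zero. For that $R$, every $z\in\mathcal A$ is at distance at least $\rho$ from all zeros, and $(1+|z|+\rho)/\rho\le16N^3+5\le\Lambda$. Apply (5). ∎

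Now let $h_i=p_ie_{\theta_i}$, $1\le i\le n$, be as in Lemma 2.1, with $\theta_i\in\Theta$ and $N\ge n(n+\ell)$. Split the indices into two nonempty ordered lists $I_1,I_2$, and assume $|\theta_i-\theta_j|\ge r$ for $i\in I_1$, $j\in I_2$. Put $n_1=|I_1|$ and $n_2=|I_2|$.

Let $W_{a,b}$ be the Wronskian of the first $a$ functions of $I_1$ followed by the first $b$ functions of $I_2$. Let $P_{a,b}$ be its polynomial part. The *polynomials of the splitting* are the $P_{a,b}$ together with
$$
\lambda_{ij}(z)=(\mu_j-\mu_i)+(v_j-v_i)z,\qquad i\in I_1,\ j\in I_2 .
$$
There are at most $3n^2$ of them. All are nonzero and have degree at most $N$.

**Lemma B.2.** *Suppose that $\mathcal P$ contains the polynomials of the splitting. The following hold on $\mathcal A$.*

*(a) $|W_{n_1,n_2}|\ge(r/2\Lambda)^{n_1n_2}\,|W_{n_1,0}|\,|W_{0,n_2}|$.*

*(b) The operator $\phi\mapsto W((h_i)_{i\in I_1},\phi)/W_{n_1,0}$ equals $(\partial-\beta_{n_1})\cdots(\partial-\beta_1)$, where the $\beta_a$ are holomorphic near $\mathcal A$ and $|\beta_a|\le R+3$. The same holds for $I_2$.*

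*Proof.* We use Jacobi's identity: for any list $H$ of functions,
$$
W\big(W(H,\phi),W(H,\chi)\big)=W(H)\,W(H,\phi,\chi).
$$
Let $i$ be the $a$th index of $I_1$ and $j$ the $b$th index of $I_2$. The identity gives
$$
\frac{W_{a,b}\,W_{a-1,b-1}}{W_{a,b-1}\,W_{a-1,b}}
=\pm\left(\lambda_{ij}+\frac{P'_{a-1,b}}{P_{a-1,b}}-\frac{P'_{a,b-1}}{P_{a,b-1}}\right).
$$
Since $\|\lambda_{ij}\|\ge r$, Lemma B.1 shows that the right side has modulus at least $r/\Lambda-r/2\Lambda=r/2\Lambda$. The product over $1\le a\le n_1$ and $1\le b\le n_2$ telescopes to (a).

The same identity gives, by induction, the classical factorization [19] in (b), with $\beta_a$ the logarithmic derivative of $W_{a,0}/W_{a-1,0}$. Explicitly,
$$
\beta_a=\mu_i+v_iz+\frac{P'_{a,0}}{P_{a,0}}-\frac{P'_{a-1,0}}{P_{a-1,0}},
$$
so $|\beta_a|\le R+3$ on $\mathcal A$. ∎

### B.2 Proof of Theorem 3.1

Merge terms with the same parameter and discard zero terms. We may assume that both groups remain nonempty, since otherwise the claim is trivial. We are then in the setting of Lemma B.2. Choose $R$ by Lemma B.1 for this splitting, and put $\kappa=1/(R+4)$. Each of $\Lambda$, $R$ and $1/\kappa$ is at most $(2N/r)^{O(1)}$.

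Let $V_1,V_2$ be the complex spans of the two groups. Define the scaled jet
$$
J_t\phi=\big(\kappa^j\phi^{(j)}(t)/j!\big)_{0\le j\le N}\in\mathbb C^{N+1}.
$$
With $B=n\ell+\binom n2$ we have $B+n-1\le N$. By Lemma 2.1, $J_0$ is injective on $V_1\oplus V_2$.

**Step 1 (The Wronskian controls volume).** Fix $t$ with $|t|=R$. For $\phi\in V_1$, put $y_1=\phi$ and $y_{a+1}=(\partial-\beta_a)y_a$. By Lemma B.2(b), $y_{n_1+1}=0$. Hence $y=(y_1,\dots,y_{n_1})$ solves
$$
y_a'=\beta_ay_a+y_{a+1}.
$$
The vector $y(t)$ is a unipotent triangular transform of $(\phi(t),\dots,\phi^{(n_1-1)}(t))$, and $W_{n_1,0}(t)\ne0$. So $V_1$ has a basis whose vectors $y(t)$ are the standard unit vectors. The Wronskian of this basis at $t$ is 1.

By Gronwall's inequality, each of these basis functions has modulus at most $\exp((R+4)\kappa)<3$ on $|z-t|\le\kappa$. By Parseval's identity, its scaled jet has Euclidean norm at most 3. Hadamard's inequality and a change of basis now give, for every basis $\chi_1,\dots,\chi_{n_1}$ of $V_1$,
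$$
|J_t\chi_1\wedge\dots\wedge J_t\chi_{n_1}|_2\le3^{n_1}\,|W(\chi_1,\dots,\chi_{n_1})(t)|.
$$
Divide both sides by $|\prod_{i\in I_1}e_{\theta_i}(t)|$. The left side becomes the norm of an entire vector-valued function of $t$. The maximum principle on $|t|\le R$ gives
$$
|J_0\chi_1\wedge\dots\wedge J_0\chi_{n_1}|_2\le3^{n_1}R^N\|Q_1\|, \tag{6}
$$
where $Q_1$ is the polynomial part of $W(\chi_1,\dots,\chi_{n_1})$. The same holds for $V_2$, with polynomial part $Q_2$.

**Step 2 (A lower bound for the full Wronskian).** Choose bases $\chi_1,\dots,\chi_{n_1}$ of $V_1$ and $\chi_{n_1+1},\dots,\chi_n$ of $V_2$, each with orthonormal images under $J_0$, such that $\chi_1=f_1/|J_0f_1|_2$. By (6), both $\|Q_1\|$ and $\|Q_2\|$ are at least $3^{-n}R^{-N}$.

Let $Q$ be the polynomial part of $W=W(\chi_1,\dots,\chi_n)$. Lemma B.2(a) is unaffected by changes of basis within $V_1$ and $V_2$. Also, $Q_1,Q_2$ are scalar multiples of members of $\mathcal P$. Evaluating at $z=R$, we obtain
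$$
R^N\|Q\|\ge|Q(R)|\ge(r/2\Lambda)^N\Lambda^{-2N}\|Q_1\|\,\|Q_2\|.
$$
Therefore
$$
\|Q\|\ge(r/2N)^{O(N)}. \tag{7}
$$

**Step 3 (An upper bound).** Put $f=f_1+f_2$. Since $f_2\in V_2$, replacing $\chi_1$ by $f/|J_0f_1|_2$ does not change $W$.

Write $[\phi]_m=\|\phi(\kappa\,\cdot)\|_m$. This seminorm is submultiplicative. It satisfies $[\phi']_{m-1}\le(N/\kappa)[\phi]_m$ for $m\le N$, and $[\phi]_N\le\sqrt{N+1}\,|J_0\phi|_2$. Expand the determinant, using $\deg Q\le B$ and $B+n-1\le N$:
$$
\|Q\|\le5^n\|W\|_B\le5^n\kappa^{-N}[W]_B
\le5^n\kappa^{-N}\,n!\,(N/\kappa)^{\binom n2}(N+1)^{n/2}\,\frac{|J_0f|_2}{|J_0f_1|_2}.
$$
As $n^2\le N$, comparison with (7) gives $|J_0f_1|_2\le(2N/r)^{O(N)}|J_0f|_2$. Finally, $|J_0f|_2\le\|f\|_N$ and $\|f_1\|_N\le\kappa^{-N}\sqrt{N+1}\,|J_0f_1|_2$. ∎

### B.3 Proof of Theorem 3.2

It suffices to show that $S(L,\tau)$ does not contain $n=D+1$ points at mutual distance at least $r$. A maximal $r$-separated subset then supplies the cover.

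Suppose that $\theta_1,\dots,\theta_n$ are such points, with polynomials $g_i$ as in the definition of $S(L,\tau)$. Put $h_i=g_ie_{\theta_i}$. Write $L=\sum_bA_b(z)\partial^b$, and choose $b$ with $\|A_b\|\ge1$.

For each $i$, consider the splitting with $I_2=\{i\}$. Apply Lemma B.1, with $n(n+D)$ in place of $N$, to $A_b$ and the polynomials of these $n$ splittings. Then $\Lambda$ and $R$ are at most $(2k/r)^{O(1)}$.

Let $L_i$ be the monic operator of order $D$ from Lemma B.2(b) that annihilates $h_j$ for all $j\ne i$. Lemma B.2(a) gives
$$
|L_ih_i(R)|\ge(r/2\Lambda)^D|h_i(R)|.
$$
Since $T_{\theta_i}g_i$ has degree at most $2D$ and $|g_i(R)|\ge\Lambda^{-D}\|g_i\|$, we also have
$$
|Lh_i(R)|\le\sqrt{2D+1}\;\tau R^{2D}\Lambda^D|h_i(R)|.
$$
The Wronskian of the $h_i$ is nonzero at $R$, so their jets of order $D$ at $R$ form a basis. Consequently, for every $\phi$ analytic near $R$,
$$
L\phi(R)=\sum_{i=1}^n\frac{Lh_i(R)}{L_ih_i(R)}\,L_i\phi(R).
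$$
Take $\phi=(z-R)^b$. The left side is $b!\,A_b(R)$, of modulus at least $\Lambda^{-D}$. Apply the $D$ factors of $L_i$ one at a time, starting on the unit disc around $R$ and shrinking the radius by $1/D$ each time. Cauchy's estimate gives $|L_i\phi(R)|\le(D+R+3)^D$.

Combining these bounds yields $1\le\tau\,(2k/r)^{O(k)}$. This contradicts the hypothesis on $\tau$ when $C_2$ is large enough. ∎

## C Proof of Theorem 4.3

Exponential tilting gives
$$
F_\psi(z):=\mathbb E\big[\psi(X)\exp(zu^\top X)\big]=\sum_iw_i\,\pi_{\psi,i}(z)\,e_{\theta_i}(z),
$$
where $\pi_{\psi,i}(z)$ is the mean of $\psi$ under $\mathcal N(\mu_i+z\Sigma_iu,\Sigma_i)$. This polynomial has degree at most 2 and norm at most 5. Write $F$ when $\psi=1$. By (3), $\|\widehat F_\psi-F_\psi\|_M\le3\eta$.

We record three elementary estimates. First, if $|\theta|\le\rho\le1$ and $g$ is the Taylor polynomial of $e_\theta$ of degree $m$, then
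$$
\|e_\theta-g\|\le5\rho^{(m+1)/2}. \tag{8}
$$
To see this, evaluate the majorant series $\exp(\rho z+\rho z^2/2)$ at $z=\rho^{-1/2}$.

Second, every normalized operator satisfies $\|Lf\|_N\le K\|f\|_M$, where $K=k(2k+1)M^D=(2k)^{O(k)}$. An exact annihilator exists by Proposition 2.3(a), so the operator chosen in Step 1 satisfies $\|L\widehat F\|_N\le3K\eta$. Hence
$$
\|LF\|_N\le6K\eta. \tag{9}
$$

Third, (4), the choice of $r$ and the inequality $C_3\ge2C_2$ give
$$
r\le s/4,\qquad \tau\le\xi\le\xi_0,\qquad \tau\ge2^{-C_2k}\,\xi_0\,(s/2k)^{C_3k^2}. \tag{10}
$$

Write $S=S(L,\tau)$. An open ball of radius $r$ meets at most nine closed dyadic squares of any given side at least $r$. By Theorem 3.2, $|\mathcal C|\le9D<18k$.

### C.1 Accuracy of the Group Moments

Assign each $i$ with $\theta_i\in S$ to the center $c(i)\in\mathcal C$ of a square containing $\theta_i$. Let $I_\Gamma$ be the set of indices assigned to centers in $\Gamma$, and put
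$$
y_\Gamma(\psi)=\sum_{i\in I_\Gamma}w_i\,\pi_{\psi,i}(0).
$$
Any two indices in $I_\Gamma$ satisfy
$$
|\theta_i-\theta_j|<19ks. \tag{11}
$$

**Lemma C.1.** *For a sufficiently large absolute integer $C_3$, the following holds. If $\eta\le\tau$ and the atoms with $\theta_i\notin S$ have total weight at most $\tau$, then $|\widehat y_\Gamma(\psi)-y_\Gamma(\psi)|\le\xi$ for all $\Gamma$ and $\psi$.*

*Proof.* Let $F_\psi^S$ be the part of $F_\psi$ coming from the atoms with $\theta_i\in S$. Then $\|\widehat F_\psi-F_\psi^S\|_N\le28\tau$.

Write $e_{\theta_i}=e_{c(i)}e_{\theta_i-c(i)}$, and truncate the last factor at degree $2C_2k$. By (8), this gives a feasible fit in Step 3 within $125\,r^{C_2k}=125(2k)^{C_2k}\tau$ of $F_\psi^S$. The optimal fit therefore satisfies
$$
\Big\|\sum_cp_c^\psi e_c-F_\psi^S\Big\|_N\le\big(56+125(2k)^{C_2k}\big)\tau .
$$
The difference on the left has at most $19k$ terms, of degree at most $\ell$. Let $f_1$ consist of the terms belonging to $\Gamma$ and $I_\Gamma$. Their parameters are at distance at least $s-2r\ge s/2$ from all the others. Since $f_1(0)=\widehat y_\Gamma(\psi)-y_\Gamma(\psi)$, Theorem 3.1 bounds this error by
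$$
(4N/s)^{C_1N}\big(56+125(2k)^{C_2k}\big)\tau .
$$
As $N=O(k^2)$, this is at most $\xi$ for large $C_3$. ∎

Assume the conclusion of the lemma. A group with empty $I_\Gamma$ has $\widehat w_\Gamma\le\xi\le\sqrt\xi$ and is discarded. So at most $k$ groups are kept.

For a kept group, let $\bar\mu_\Gamma$ and $\bar\Sigma_\Gamma$ be the mean and covariance of the normalized submixture indexed by $I_\Gamma$. Put $t=\xi/\widehat w_\Gamma\le1$. The first and second moments of that submixture are bounded entrywise by 1 and 2. The ratios in Step 4 therefore estimate them with entrywise errors at most $2t$ and $3t$.

Before the multiple of $I_d$ is added, the covariance estimate thus has entrywise error at most $11t$, and operator norm error at most $11dt$. Hence $\widehat\Sigma_\Gamma\succeq0$, and
$$
\max\big\{\|\widehat\mu_\Gamma-\bar\mu_\Gamma\|_2,\ \|\widehat\Sigma_\Gamma-\bar\Sigma_\Gamma\|_{\rm op}\big\}\le24d\,\xi/\widehat w_\Gamma . \tag{12}
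$$

### C.2 Proof of Part (a)

**Step 1 (Almost all the mass lies in $S$).** Put $r_1=(r/2k)^{C_4}$, with the absolute constant $C_4$ so large that $kr_1\le1$ and $125K(kr_1)^k\le\tau/2$. Join indices $i,j$ when $|\theta_i-\theta_j|<r_1$. Let $I$ be a connected component of total weight $w_I\ge\tau/k$, and put $F_I=\sum_{j\in I}w_je_{\theta_j}$. Theorem 3.1, applied to $LF$, and (9) give
$$
\|LF_I\|_N\le6K\eta\,(2N/r_1)^{C_1N}.
$$
Fix $i\in I$. Every $j\in I$ has $|\theta_j-\theta_i|\le kr_1$. By (8) and $D+1=2k$, there is a polynomial $g$ of degree at most $D$ with $g(0)=1$ and
$$
\|F_I/w_I-g\,e_{\theta_i}\|\le25(kr_1)^k .
$$
The degree of $T_{\theta_i}g$ is at most $2D\le N$, so
$$
|T_{\theta_i}g|_2\le5\,\|L(ge_{\theta_i})\|_N\le\frac{30kK\eta}{\tau}(2N/r_1)^{C_1N}+125K(kr_1)^k .
$$
The right side is at most $\tau$, and also $\eta\le\tau$, once $\eta\le(r/2k)^{C_5k^2}$ for a large absolute $C_5$. By (10),
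$$
r/2k=\tau^{1/(C_2k)}\ge(\gamma\varepsilon/2kd)^{O(k)},
$$
so the hypothesis on $\eta$ suffices. Since $|g|_2\ge1$, we conclude that $\theta_i\in S$.

The remaining components have total weight at most $\tau$. Hence Lemma C.1 applies.

**Step 2 (The Wasserstein error).** By (11) and faithfulness, the atoms in $I_\Gamma$ are within $\varepsilon/4$ of each other. Each of them is thus within $\varepsilon/4+(\varepsilon/4)^2\le\varepsilon/2$ of $(\bar\mu_\Gamma,\bar\Sigma_\Gamma)$. If $\Gamma$ is kept, then by (12) each is within $\varepsilon/2+24d\sqrt\xi$ of the estimated atom.

A discarded group has true weight at most $2\sqrt\xi$, and at most $k$ groups have positive true weight. So the true weight outside the kept groups is at most $3k\sqrt\xi$. Let $Z$ be the sum of the kept $\widehat w_\Gamma$. Then $|Z-1|\le4k\sqrt\xi<1$, and
$$
\sum_{\Gamma\text{ kept}}\big|\widehat w_\Gamma/Z-y_\Gamma(1)\big|\le5k\sqrt\xi .
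$$
Thus all but $5k\sqrt\xi$ of the mass can be coupled within groups. Any true atom and any estimated atom are at distance at most 3. Therefore
$$
W_1(\widehat G,G)\le\varepsilon/2+24d\sqrt\xi+15k\sqrt\xi\le\varepsilon . \qquad ∎
$$

### C.3 Proof of Part (b)

The points $\theta_i$ are at mutual distance at least $\gamma\delta$. Apply Theorem 3.1 to $LF$, with a single term as $f_1$. By (9),
$$
|T_{\theta_i}1|_2\le\frac{30K\eta}{\delta}(2N/\gamma\delta)^{C_1N}.
$$
By (10), $\tau\ge\varepsilon(\gamma\delta/2kd)^{O(k^2)}$. For large $C$, the right side above is at most $\tau$, and $\eta\le\tau$. So every $\theta_i$ lies in $S$, and Lemma C.1 applies.

By (11), each $I_\Gamma$ has at most one element. If it has one, then $\widehat w_\Gamma\ge\delta-\xi\ge\delta/2>\sqrt\xi$, and the group is kept. The kept groups therefore correspond bijectively to the atoms. By (12), each atom is estimated to within $48d\xi/\delta\le\varepsilon$. The normalized weights have total error at most $2k\xi\le\varepsilon$. ∎

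### C.4 Running Time

The numbers $r$, $\tau$ and $\xi$ have polynomial bit length. Step 1 consists of $k(2k+1)$ linear programs: fix one coefficient at 1 and restrict the others to $[-1,1]$. Step 3 consists of $O(d^2)$ linear programs. The Taylor coefficients of each $e_c$ are rational, so all these programs have polynomial size and are solved in polynomial time [14].

For Step 2, regard $T_\theta$ as a $(2D+1)\times(D+1)$ matrix whose entries are polynomials in $\theta$ of degree at most $D$. A point of $\Theta$ lies in $S$ exactly when some leading principal minor of $T_\theta^\top T_\theta-\tau^2I$ is nonpositive. These $2k$ minors are bivariate polynomials of degree $O(k^2)$, computable in polynomial time by interpolation.

For a fixed number of real variables, the solvability of a system of polynomial inequalities is decidable in time polynomial in their number, degrees and coefficient lengths [20]. So we can test in polynomial time whether a dyadic square meets $S$.

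Start with the two unit squares forming $\Theta$, and repeatedly subdivide those that meet $S$. At most $9D$ squares survive at each level down to side $r$. Hence $O(k\log(1/r))$ tests suffice. Step 4 is rational arithmetic, with the threshold tested after squaring. ∎

## D Proofs for Auxiliary Results

**Proof of Proposition 4.2.** Fix two atoms at distance $\Delta>0$. One of the forms $x^\top(\mu_i-\mu_j)$ and $x^\top(\Sigma_i-\Sigma_j)x$ has a coefficient of modulus at least $\Delta/d$. Call this form $\Phi$, and let $x_a$ be a variable in the corresponding monomial.

Regard $\Phi$ as a polynomial in $x_a$. Its norm is at least $\Delta/dq$, except with probability at most $2/q$. This is immediate if the monomial is $x_a$ or $x_a^2$. If it is $x_ax_b$ with $b\ne a$, the coefficient of $x_a$ is affine in $x_b$ with slope of modulus at least $\Delta/d$, so at most two grid values of $x_b$ fail.

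Given the other coordinates, $x_a$ is at distance less than $1/q$ from a zero of this polynomial with probability at most $4/q$. Outside these two events, (5) gives $|\Phi(x)|\ge\Delta/9dq^3$. Hence $|\theta_i-\theta_j|\ge\Delta/9d^3q^3$. A union bound over pairs gives failure probability at most $3k^2/q=0.01$. ∎

**Proof of Corollary 4.4.** For $p\ge2$, each coordinate of $X$, and also $u^\top X$, has $L^p$ norm at most $1+\sqrt p$. By Hölder's inequality, each variable $\psi(X)(u^\top X)^j$ with $j\le M$ has second moment at most
$$
\big(1+\sqrt{2M+4}\big)^{2M+4}=(2k)^{O(k^2)}.
$$
There are $O(k^2d^2)$ such variables. By Chebyshev's inequality, $n\ge(2k)^{O(k^2)}d^2\eta^{-2}$ observations make all empirical means accurate to $\eta/2$ with probability at least $0.99$. Round them to accuracy $\eta/2$, and apply Proposition 4.2 and Theorem 4.3. ∎
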